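\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Hyp}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\n{\mathfrak n}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Betti numbers of Einstein four-manifolds]
{Betti numbers and Euler characteristic of closed Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C25, 53C23}
\keywords{Einstein metric, Betti number, collapsing, harmonic form}

\begin{abstract}
We prove that every closed, non-flat Einstein four-manifold $M$ satisfies
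\[
b_0(M)+\dots+b_4(M)\le C\chi(M),
\]
where $C$ is a universal constant. The metric may be arbitrarily collapsed, and nothing is assumed about its diameter or its Sobolev constant. This is a new obstruction to the existence of Einstein metrics, and it depends only on real homology. It applies, for example, to the connected sum of $k$ copies of $S^1\times S^3$ and $k$ copies of $S^2\times S^2$ when $k$ is large.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the Einstein equation
\begin{equation}\label{einstein}
\Ric_g=\lambda g
\end{equation}
on a closed connected manifold $M$ of dimension four. By the Chern--Gauss--Bonnet formula, the energy $\int_M|\Rm|^2$ of a solution is a fixed multiple of the Euler characteristic $\chi(M)$. For oriented $M$ one has $\chi=2-2b_1+b_2$, which leaves room for $b_1$ and $b_2$ to be both very large while the energy stays bounded. We shall show that this does not happen: if $g$ is not flat, then
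\begin{equation}\label{main}
\sum_{k=0}^4 b_k(M)\le C\chi(M)
\end{equation}
with a universal constant $C$. For $\lambda\ge0$ this follows from Bochner's theorem, so the problem concerns $\lambda<0$. As far as we know, it was open whether $b_1$ is bounded by any function of $\chi$.

Few restrictions on the topology of an Einstein four-manifold are known (see the surveys \cite{An,Le}). The Euler characteristic controls the signature, by the Hitchin--Thorpe inequality. It also controls the simplicial volume \cite{Gr1} and the minimal volume entropy (see \cite{Sa}). Seiberg--Witten theory gives further obstructions, also for some manifolds with free fundamental group \cite{IL}, but these depend on the smooth structure.

Upper bounds for the Betti numbers have been obtained under additional assumptions. A \emph{diameter bound} controls $b_1$ \cite{Gr2}, and together with a \emph{lower volume bound} it leaves finitely many diffeomorphism types \cite{AC,CN}. Estimates of Cwikel--Lieb--Rozenblum type bound Betti numbers by curvature integrals, with constants which depend on a \emph{Sobolev or Yamabe constant} \cite{BB,GKS}. For K\"ahler--Einstein metrics, (\ref{main}) follows from the classical inequalities for surfaces of general type. In the opposite direction, Ozuch \cite{Oz} has shown that a complete Ricci-flat four-manifold with finite $b_2$ has finite energy.

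The closest earlier work is that of Cheeger and Tian \cite{CT}. Their $\epsilon$-regularity theorem shows that, outside at most $C\chi$ unit balls, $M$ is collapsed with bounded curvature. It does not bound the size or the topology of the collapsed part. Products of two degenerating hyperbolic surfaces show that this part can have arbitrarily large diameter, can carry cohomology, and can collapse with different ranks in different places.

We shall prove that a harmonic one-form, measured with a suitable weight, attains its maximum near a set which is covered by $C\chi$ unit balls. Such a form is then determined by its values at $C\chi$ points, in the spirit of \cite{CM}. The weight is $(\ell_1\ell_2)^{2/3}$, where $\ell_1$ and $\ell_2$ are the sizes of the two shortest independent loops. Where both loops are short, the weighted norm obeys a strict maximum principle. Where only one is short, we use a \emph{divergence identity} for Killing fields. It produces a non-negative measure, of total mass at most $C\chi$, which can vanish in a limit only if that limit is locally the product of a hyperbolic cusp and a hyperbolic plane. On this product a Liouville theorem holds.

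Several ideas come from elsewhere. Bochner formulae for Killing fields and for the volume of orbits were used to study collapsing in \cite{Ro,NT}, and negative Einstein metrics with symmetry in \cite{BL}. Our maximum principle is related to the curvature-dimension condition of \cite{Wy}. The divergence identity is akin to the transgression formula of \cite{CT} and to the identities of Israel--Robinson type in \cite{AADNS}. The use of negative powers of $\ell_1$ and $\ell_1\ell_2$ is modelled on \cite{EMM}.

Here is the plan. Section 2 fixes the notation and collects facts about short loops and collapsed limits. Sections 3 and 4 treat collapse in several directions and in one direction, respectively. In Section 5 we prove (\ref{main}), and in Section 6 we apply it to connected sums.

\section{Notation and preliminaries}

Up to Theorem \ref{theorem} we work under the following assumption.

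\begin{Hyp}\label{hyp}
$(M,g)$ is a closed, connected, oriented four-manifold with $\Ric=-3g$.
\end{Hyp}

We write $\chi=\chi(M)$. We denote by $|E|$ the volume of a set $E$ and by $d_E$ the distance from it. The letters $c,C$ stand for positive constants independent of $M$. In statements about a limit space they may depend on that space. We write $a\asymp b$ for $cb\le a\le Cb$. The Chern--Gauss--Bonnet formula gives
\[
\chi\ge1,\qquad |M|+\int_M|\Rm|^2\le C\chi .
\]
The covering properties which follow from the Bishop--Gromov inequality will be used without comment.

\begin{Theorem}[{\cite[Theorem 0.8]{CT}}]
There are universal constants $\epsilon,C>0$ such that $\int_{B(x,1)}|\Rm|^2\le\epsilon$ implies $|\Rm|\le C$ on $B(x,1/2)$.
\end{Theorem}

Let $P$ be a maximal $2$-separated subset of the set where this integral exceeds $\epsilon$. If that set is empty, let $P$ be a single point. Then $\#P\le C\chi$, and $|\Rm|\le C$ on $\{d_P\ge2\}$. We set
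\[
\Omega:=\{d_P>6\}.
\]

We recall some standard facts on geodesic loops (see \cite{BK,Fu}). Fix a small universal $r>0$. If $d_P(x)>3$, the \emph{chart} at $x$ is the ball $\tilde B(100r)\subset T_xM$ with the metric $\exp_x^*g$. By elliptic regularity, the charts have uniformly bounded geometry of all orders. All local computations and elliptic estimates are made in charts.

A geodesic loop at $x$ of length at most $10r$ acts on the chart as a local isometry $\gamma$ with $\exp_x\circ\gamma=\exp_x$. If $\gamma\ne1$, it has no fixed point. By the centre of mass construction,
\begin{equation}\label{torsion}
\gamma\neq1\ \text{ and }\ \gamma0,\gamma^20,\dots,\gamma^j0\in\tilde B(r)\quad\text{imply}\quad\gamma^j\ne1 .
\end{equation}
Let $n(x)$ be the number of loops of length less than $2r$. A point of $B(x,r)$ has at most $n(x)$ preimages in $\tilde B(r)$ and at least $n(x)$ in $\tilde B(3r)$. Hence $n(x)|B(x,r)|\asymp1$, and for a measure $\nu\ge0$ with lift $\tilde\nu$,
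\begin{equation}\label{average}
c\,\tilde\nu(\tilde B(r))\le\frac{\nu(B(x,r))}{|B(x,r)|}\le C\,\tilde\nu(\tilde B(3r)).
\end{equation}

If the rotational part of $\gamma$ is close to the identity, let $\xi(\gamma)\in T_xM\oplus\mathfrak{so}(T_xM)$ be the pair formed by $\gamma0$ and the logarithm of the rotational part. Set $|\gamma|:=|\xi(\gamma)|$. An isometry is a smooth function of its one-jet. Therefore
\begin{equation}\label{product}
\|\gamma-\mathrm{id}\|_{C^k}\le C_k|\gamma|,\qquad
\xi(\gamma\gamma')=\xi(\gamma)+\xi(\gamma')+O(|\gamma||\gamma'|),
\end{equation}
and, as long as $|a||\gamma|+|b||\gamma'|$ is small,
\begin{equation}\label{words}
\xi(\gamma^a\gamma'^b)=a\xi(\gamma)+b\xi(\gamma')+O\big((|a||\gamma|+|b||\gamma'|)^2\big).
\end{equation}
If the base point is moved by at most $r$, then $\xi(\gamma)$ becomes $\Theta\xi(\gamma)+O(|\gamma|^2)$. Here $\Theta$ is linear, independent of $\gamma$, and $\|\Theta^{\pm1}\|\le2$. By the \emph{angle} of two non-trivial loops we mean the angle between the lines $\R\xi(\gamma)$ and $\R\xi(\gamma')$. Fix a small universal $\epsilon_0\ll r$.

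\begin{Def}
We denote by $\ell_1(x)$ the least of $\epsilon_0$ and of the numbers $|\gamma|$, $\gamma\ne1$. We denote by $\ell_2(x)$ the least of $\epsilon_0$ and of the numbers $\max(|\gamma|,|\gamma'|)$, where $\gamma,\gamma'$ have angle at least $\pi/4$.
\end{Def}

If $\ell_1<\epsilon_0$, we let $\gamma_1$ be a loop with $|\gamma_1|=\ell_1$. If $\ell_2<\epsilon_0$, one member of a minimizing pair has angle at least $\pi/8$ with $\gamma_1$, and we call it $\gamma_2$.

\begin{Lemma}\label{loops}\
\begin{enumerate}
\item If $\gamma\neq1$ and $|\gamma|<\ell_2$, then $\gamma=\gamma_1^j$ with $|j|\ell_1\le10|\gamma|$. In particular $|\gamma_2|=\ell_2$.
\item For each $\alpha>0$ there is $c_\alpha>0$ with the following property. If $\gamma,\gamma'$ have angle at least $\alpha$ and $|\gamma|,|\gamma'|\le c_\alpha$, then
\[
\ell_2\le2\max(|\gamma|,|\gamma'|),\qquad \ell_1\ell_2\le2|\xi(\gamma)\wedge\xi(\gamma')|.
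\]
\item If $d(x,y)\le r$, then $\ell_k(y)\le C\ell_k(x)$ for $k=1,2$.
\item $c\,\ell_1\ell_2^{9}\le|B(x,r)|\le C\ell_1\ell_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The angle of $\gamma$ and $\gamma_1$ is less than $\pi/4$. So for one choice of sign, $|\xi(\gamma)\pm\xi(\gamma_1)|\le|\gamma|-\ell_1/5$. By (\ref{product}), $|\gamma\gamma_1^{\pm1}|\le|\gamma|-\ell_1/10$, and we iterate. By (\ref{words}), the angle of such a power with $\gamma_1$ is $O(\epsilon_0)$, so it cannot be $\gamma_2$.

(2) Take a reduced basis $\eta_1,\eta_2$ of the lattice generated by $\xi(\gamma)$ and $\xi(\gamma')$. Then $|\eta_1|\le|\eta_2|\le\max(|\gamma|,|\gamma'|)$, and the two lines make an angle of at least $\pi/3$. If $\eta_k=a\xi(\gamma)+b\xi(\gamma')$, then $|a||\gamma|+|b||\gamma'|\le C_\alpha|\eta_k|$. By (\ref{words}), $\xi(\gamma^a\gamma'^b)$ equals $\eta_k$ up to a small relative error. Thus $\ell_k\le1.1|\eta_k|$, and both inequalities follow.

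(3) We may assume that $\ell_k(x)$ is very small, because $\ell_k\le\epsilon_0$. Move $\gamma_1$ to $y$ if $k=1$. If $k=2$, move $\gamma_1$ and $\gamma_2$ and apply (2).

(4) The one-jets of the loops lie in a compact set of dimension $10$. Divide it into $C\ell_2^{-10}$ cells of diameter $c\ell_2$. Two loops in the same cell differ by a loop as in (1), so $n(x)\le C\ell_2^{-9}/\ell_1$. On the other hand, by (\ref{words}) the loops $\gamma_1^a\gamma_2^b$ with $|a|\ell_1,|b|\ell_2\le c$ are distinct (omit $\gamma_k$ if $\ell_k=\epsilon_0$). So $n(x)\ge c/(\ell_1\ell_2)$.
\end{proof}

From (3) and (4) we get, for every $R$,
\begin{equation}\label{nearP}
\int_{\Omega\cap\{d_P\le R\}}(\ell_1\ell_2)^{-1}\le C_R\chi .
\end{equation}
Mollifying $(\ell_1\ell_2)^{-2/3}\circ\exp_x$ with a fixed radial kernel, we obtain a smooth function $w$ on $\{d_P>4\}$ such that
\[
w\asymp(\ell_1\ell_2)^{-2/3},\qquad|\nabla^kw|\le C_kw .
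\]

Every point of $\partial\Omega$ lies on the boundary of a ball of radius $r$ disjoint from $\Omega$, and this remains true in charts. The usual barriers show that solutions of Dirichlet problems on $\Omega$ are continuous up to the boundary. They also show that, if $x\in\Omega$ and $h$ is harmonic on $\Omega\cap B(x,1/8)$ and vanishes on $\partial\Omega$, then
\begin{equation}\label{boundary}
|dh(x)|\le C\sup_{\Omega\cap B(x,1/8)}|h| .
\end{equation}

Now let $M_i$ satisfy Hypothesis \ref{hyp}, and let $x_i\in M_i$ with $d_P(x_i)\to\infty$. We use the compactness theory of \cite{Fu,CFG}, in the form given in \cite[Section 5]{Lo}. Along a subsequence, the charts at bounded distance from $x_i$ converge smoothly, together with the local isometries between them which cover the identity of $M_i$. We call the result a \emph{limit space}. It has the following properties.
\begin{itemize}
\item It is a union of smooth Einstein charts of bounded geometry, with a closed pseudogroup of local isometries. Paths may jump by elements of the pseudogroup, and geodesics extend indefinitely.
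\item Its orbit space is the pointed Gromov--Hausdorff limit of $(M_i,x_i)$. In our situation this is not compact.
\item Tensors on $M_i$ with local bounds on their derivatives subconverge to \emph{invariant} tensors. We denote the limit of $w/w(x_i)$ again by $w$.
\item The Killing fields whose flows belong to the pseudogroup form a locally constant sheaf $\n$ of nilpotent Lie algebras.
\end{itemize}
A germ of $\n$ can be continued along every path, and we regard it as a multivalued field. An inequality for multivalued objects is meant to hold for all branches.

If $X\in\n$ vanishes at a point, then $\ad X$ is both skew and nilpotent, so $X$ vanishes along the orbit of that point. If the orbit is principal, the flow of $X$ also fixes its normal space, and $X=0$. Hence the principal orbits have dimension $\dim\n$. Since the orbit space is not a point, $\dim\n\le3$.

\begin{Lemma}\label{maximum}
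Let $Q\ge0$ be a bounded, continuous, possibly multivalued function on a limit space or on a product of hyperbolic planes. Suppose that $Q$ is $C^2$ where it is positive, and that there $\Delta Q+\langle W,\nabla Q\rangle\ge cQ$ with $|W|\le C$. Then $Q=0$.
\end{Lemma}

\begin{proof}
Otherwise we may assume $\sup Q=1$. Take a branch with $Q(y)>1-\eta$. In the chart at $y$, the function $Q-2\eta r^{-2}d_y^2$ has an interior maximum in $\tilde B(r)$. At that point $c(1-\eta)\le C\eta$, which is false for small $\eta$.
\end{proof}

\section{Collapse in two or more directions}

In the next two statements we consider a limit space for which $\ell_2(x_i)\to0$. We set $A:=w^{-3/2}$.

\begin{Lemma}\label{pair}
There are linearly independent commuting germs $X_1,X_2$ of $\n$ such that the multivalued function $\rho:=|X_1\wedge X_2|$ satisfies $\rho\le CA$.
\end{Lemma}

\begin{proof}
At each point, the norm $(|X|^2+|\nabla X|^2)^{1/2}$ on $\n$ induces a norm $\|\cdot\|$ on $\Lambda^2\n$. Let $y=\lim y_i$. By Lemma \ref{loops}, $\ell_2(y_i)\to0$. The loops $\gamma_1,\gamma_2$ at $y_i$ commute for large $i$, because their commutator has norm $O(\ell_1\ell_2)<\ell_1$. So the fields $(\gamma_k-\mathrm{id})/|\gamma_k|$ subconverge to independent commuting elements of $\n$. The bivectors $\xi(\gamma_1)\wedge\xi(\gamma_2)\,w(x_i)^{3/2}$ subconverge to a multiple $\Xi_y\in\Lambda^2\n$ of their exterior product. We have
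\begin{equation}\label{Xi}
\|\Xi_y\|(y)\le CA(y),\qquad \|\Xi_y\|\ge cA\ \text{ everywhere},
\end{equation}
with constants independent of $y$. Indeed, when the two loops are moved along a fixed path, their angle stays bounded below, since the limit fields stay independent. So Lemma \ref{loops}(2) applies at the end of the path.

We claim that, if $\Xi,\Xi'\ne0$ are exterior products of commuting pairs, then continuation changes $\|\Xi\|/\|\Xi'\|$ by at most a factor independent of $\Xi$, $\Xi'$ and the path. Let $x$ be the base point. The claim and (\ref{Xi}) give, along any path from $x$ to $y$,
\[
\|\Xi_x\|(y)\le C\,\|\Xi_y\|(y)\,\frac{\|\Xi_x\|(x)}{\|\Xi_y\|(x)}\le CA(y),
\]
which proves the lemma.

The claim is obvious if $\dim\n=2$. Let $\dim\n=3$. Then $\n$ is abelian or Heisenberg, and the orbit space is a line or a half-line. In the Heisenberg case every abelian plane contains the centre. So in both cases $\Xi$ and $\Xi'$ are invariant under the flows of $\n$, and their norms are constant along orbits. Let $O$ be an orbit, the extreme one in the case of a half-line. Retracting onto $O$ along normal geodesics, we see that it suffices to prove the claim along a ray normal to $O$, for arclength $t\ge1$.

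Let $G(t)$ be the scalar product on $\n$ given by the values of the fields along the ray. Set $\sigma=\sqrt{\det G}$, and let $S=\frac12G^{-1}G'$ be the shape operator of the orbits. By Riccati comparison, $|S|\le C$ for $t\geq1$. The orbits therefore have bounded curvature, so the structure constants of $(\n,G)$ are bounded, and $|\nabla X|\le C|X|$ for $X\in\n$. The Einstein equation gives
\begin{equation}\label{ode}
(\sigma S)'=\sigma(3\,\mathrm{Id}+\Ric_t),\qquad \tr(S\circ\ad X)=0\quad(X\in\n),
\end{equation}
where $\Ric_t$ is the Ricci endomorphism of the orbit. In the Heisenberg case, $\Ric_t$ is positive on the centre and scalar on its orthogonal complement, and the second equation says that $S$ preserves the centre.

Thus in both cases $S$ induces a symmetric endomorphism of $\n/[\n,\n]$. By (\ref{ode}), its trace-free part has norm $\kappa/\sigma$ with $\kappa$ constant. Suppose $\kappa\ne0$. Then $\sigma\ge c$. Let $k$ be the eigenvalue of $S$ on the centre in the Heisenberg case, and $k=\frac13\tr S$ in the abelian case. We have $(\sigma k)'\ge3\sigma$ and $|k|\le C$. So $\sigma k$, and hence $\sigma$, grows exponentially.

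In all cases, then, $\int_1^\infty\kappa/\sigma<\infty$. It follows that the conformal class induced by $G(t)$ on $\n/[\n,\n]$ stays in a compact set. This gives the claim in the abelian case. In the Heisenberg case we add that $|Z\wedge X|$, for $Z$ central, is $|Z|$ times the quotient norm of $X$.
\end{proof}

\begin{Prop}\label{liouville2}
One has $\inf w=0$. Moreover, let $\omega$ be a closed invariant one-form with $|\omega|\le Cw$ and $d\dv\omega=\mu\omega$ for a constant $\mu\ge0$. Then $\omega=0$.
\end{Prop}

\begin{proof}
Take $X_1,X_2$ and $\rho$ from Lemma \ref{pair}. Independent Killing fields cannot be pointwise proportional on an open set, so $\rho>0$ on a dense set.

\emph{Step 1.} A Killing field $Y$ satisfies $\frac12\Delta|Y|^2=|\nabla Y|^2+3|Y|^2$. Since $\nabla Y$ is skew, $|\nabla Y|^2\ge2|\nabla|Y||^2$. Hence
\begin{equation}\label{logY}
\Delta\log|Y|\ge3\quad\text{where }Y\ne0 .
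\end{equation}
At a point where $\rho>0$, make $X_1,X_2$ orthonormal by a constant change of basis. The vectors $\nabla\langle X_a,X_b\rangle=-2\nabla_{X_a}X_b$ are orthogonal to $X_1$ and $X_2$. So, by skewness again,
\begin{equation}\label{logrho}
\Delta\log\rho=6+\sum_a|\nabla X_a|^2-2\sum_{a,b}|\nabla_{X_a}X_b|^2\ge6 .
\end{equation}
By Lemma \ref{maximum}, $\rho$ is unbounded. Hence $\inf w=0$.

\emph{Step 2.} Let $d$ be the distance from the orbit of the base point. We show that
\begin{equation}\label{growth}
\rho\le Ce^{\sqrt6\,d}.
\end{equation}
This is clear for $d\le2$. Consider a minimizing geodesic of length $D>2$ from that orbit to a point where a given branch of $\rho$ is positive. Let $S(t)$, $0<t<D$, be the Hessian of the distance along it. Riccati comparison gives $S\le C$ on $[1,D)$ and $S\ge-C$ on $[1,D-1]$. Since $\tr S'+|S|^2=3$, we get $\int_1^{D-1}|S|^2\le3D+C$. The flows of the $X_a$ preserve the distance, so $X_a'=SX_a$. Thus $(\log\rho)'$ is the trace of $S$ on a two-plane, and is at most $\sqrt2|S|$. The Cauchy--Schwarz inequality gives (\ref{growth}).

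\emph{Step 3.} Since $\omega$ is closed and invariant, the functions $\omega(X_a)$ are constant. We show that they vanish. The Killing field
\[
Y:=\omega(X_1)X_2-\omega(X_2)X_1
\]
satisfies $|Y|\le\rho|\omega|\le C\rho^{1/3}\le Ce^{\sqrt6\,d/3}$. Suppose $Y\ne0$. As $\sqrt6/3<0.9$, the function
\[
\log|Y|-0.9\sqrt{d^2+16}
\]
tends to $-\infty$ as $d\to\infty$, uniformly over the branches. Bounded families of Killing fields on a chart are precompact. So the supremum is attained by a branch or by a limit of branches. By Laplacian comparison, in the barrier sense,
\[
\Delta\sqrt{d^2+16}\le\frac14+\frac{3d\coth d}{\sqrt{d^2+16}}\le\frac{13}4 .
\]
Since $0.9\cdot13/4<3$, this contradicts (\ref{logY}).

\emph{Step 4.} At a point where $\rho|\omega|>0$, set
\[
e=\omega^\sharp/|\omega|,\qquad H=\nabla\omega/|\omega|,\qquad p=\partial_e\log\rho .
\]
The tensor $H$ is symmetric. By Step 3, the plane spanned by $X_1,X_2$ is orthogonal to $e$. Taking the $X_a$ orthonormal at the point, the trace of $H$ on this plane is $-\sum_a\langle e,\nabla_{X_a}X_a\rangle=p$. Bochner's formula gives
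\begin{align*}
\Delta\log|\omega|&=\mu-3+|H|^2-2|He|^2\\
&=\mu-3+\big|H|_{e^\perp\times e^\perp}\big|^2-H(e,e)^2\\
&\ge-3+\tfrac12p^2-(\partial_e\log|\omega|)^2 .
\end{align*}
Let $\phi=\log(\rho^{2/3}|\omega|)$. Using (\ref{logrho}) and Young's inequality, we obtain
\[
\Delta\phi\ge1+\tfrac12p^2-(\partial_e\phi-\tfrac23p)^2\ge1-9|\nabla\phi|^2 .
\]
So $Q=e^{9\phi}=\rho^6|\omega|^9$ satisfies $\Delta Q\ge9Q$. It is bounded by Lemma \ref{pair}, and Lemma \ref{maximum} gives $Q=0$.
\end{proof}

We return to $M$ and construct a supersolution.

\begin{Prop}\label{super}
There are a function $\mu$ with universal $C^{0,1}$ bound and a solution $u$ of $-\Delta u+\mu u=w$ on $\Omega$ such that $0\le u\le Cw$ and
\begin{equation}\label{supersol}
\Delta u\le-w+C\ell_1^{-2/3}\quad\text{on }\{d_P\ge C\}.
\end{equation}
Moreover,
\begin{equation}\label{int1}
\int_\Omega w\le C\chi+C\int_\Omega\ell_1^{-2/3}.
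\end{equation}
\end{Prop}

\begin{proof}
Fix a universal $\Lambda>0$ with $|\Delta w|\le\Lambda w$. For small $\delta>0$, set
\[
K=\{d_P\le8\}\cup\{x\in\Omega\mid\ell_2(x)\ge\delta\},\qquad\mu=2\Lambda(1-\delta d_K)_+ .
\]
Let $u\ge0$ be the solution which vanishes on $\partial\Omega$. Let $N=\max u/w$ be attained at $x$. At that point $\Delta u\le N\Lambda w$, so $1\ge(\mu(x)-\Lambda)N$. If $N>2/\Lambda$, this forces $d_K(x)\ge1/(4\delta)$.

We claim that $N$ is bounded independently of $M$ for some $\delta$. If not, there are examples with $\delta_i\to0$ and $N_i\to\infty$. Then $d_P(x_i)\to\infty$ and $\ell_2(x_i)\to0$. Along a subsequence, $\mu_i$ tends to a constant $\mu\ge0$. The functions $u_i/u_i(x_i)$ tend to an invariant solution of $\Delta u=\mu u$ on the limit space, with $0\le u\le w$ and $u=1$ at the base point. Elliptic estimates give $|du|\le Cw$. By Proposition \ref{liouville2}, $u\equiv1$, and this contradicts $\inf w=0$.

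Fix such a $\delta$. By Lemma \ref{loops}(3), at a point where $\mu>0$ either $d_P\le C$ or $\ell_2\ge c$. This gives (\ref{supersol}). Finally, test the equation with a Lipschitz function which is $0$ for $d_P\le7$ and $1$ for $d_P\ge8$. Since $|du|\le Cw$ for $d_P\ge7$, inequality (\ref{int1}) follows from (\ref{nearP}).
\end{proof}

\section{Collapse in one direction}

Let $X$ be a nowhere vanishing vector field on an open part of a chart. Let $F$ be the skew part of the endomorphism $v\mapsto\nabla_vX$. Split it as $F=F^++F^-$ into its self-dual and anti-self-dual parts. These commute, and $(F^\pm)^2=-f_\pm^2\,\mathrm{Id}$ with $f_\pm\ge0$. We normalize the norms on $\Lambda^\pm$ so that $|F^\pm|=f_\pm$. The singular values of $F$ are $f_++f_-$ and $|f_+-f_-|$, each counted twice. For $q\in\{1,4/3\}$ define
\begin{gather*}
\mathcal L^\pm:=\Delta+4|X|^{-2}\nabla_{F^\pm X},\qquad T:=2|X|^{-4}(F^+-F^-)X,\\
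Z_q:=|X|^{-2}\nabla(f_+^q+f_-^q)+(f_+^q-f_-^q)\,T .
\end{gather*}
The field $Z_q$ is even in $X$ and homogeneous of degree $q-2$.

\begin{Lemma}\label{identity}
If $X$ is a Killing field, then $\mathcal L^\pm F^\pm=0$ and $|\nabla F^\pm|\asymp|X|$. In the sense of distributions,
\begin{gather}
\dv Z_q=|X|^{-2}\big(\mathcal L^+f_+^q+\mathcal L^-f_-^q\big),\label{divZ}\\
\mathcal L^\pm f_\pm\ge0,\qquad\mathcal L^\pm f_\pm^{4/3}\ge c\,(|X|+|F|)^{-2/3}|X|^2 .\label{kato}
\end{gather}
\end{Lemma}

\begin{proof}
A Killing field satisfies $\nabla_vF=R(v\wedge X)$, where $R(v\wedge X)$ is the curvature endomorphism. Let $R^+$ be its self-dual part. Since $g$ is Einstein, $R^+$ is divergence free and vanishes on $\Lambda^-$. Its trace on $\Lambda^+$ is a non-zero constant. As $v\mapsto(v\wedge X)^+$ is a homothety from $X^\perp$ onto $\Lambda^+$, we get $|\nabla F^+|\asymp|X|$.

Let $(e_j)$ be an orthonormal frame. Then $\sum_je_j\wedge F^\pm e_j\in\Lambda^\pm$, and for every unit vector $e$ one has $\sum_je_j\wedge F^+e_j=4(e\wedge F^+e)^+$. Taking $e=X/|X|$, we find
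\begin{align*}
\Delta F^+=\sum_jR^+(e_j\wedge Fe_j)&=4|X|^{-2}R^+(X\wedge F^+X)\\
&=-4|X|^{-2}\nabla_{F^+X}F^+ .
\end{align*}
The same argument applies to $F^-$.

Next, $\nabla|X|^2=-2FX$. Also, $F^+-F^-$ is divergence free, because it is the Hodge dual of an exact two-form. Therefore
\[
\tfrac12\dv T=|X|^{-4}\tr\big((F^+-F^-)F\big)+4|X|^{-6}\langle FX,(F^+-F^-)X\rangle .
\]
The trace is $-4(f_+^2-f_-^2)$ and the scalar product is $(f_+^2-f_-^2)|X|^2$. So $\dv T=0$. Hence, for every function $\varphi$,
\[
|X|^{-2}\mathcal L^\pm\varphi=\dv\big(|X|^{-2}\nabla\varphi\pm\varphi T\big),
\]
which gives (\ref{divZ}). Finally, let $f=(f_\pm^2+\eta)^{1/2}$ with $\eta>0$. The chain rule gives
\begin{equation}\label{regularized}
\mathcal L^\pm f^q\ge q(q-1)f^{q-2}|\nabla F^\pm|^2-qf^{q-1}|\mathcal L^\pm F^\pm| .
\end{equation}
Letting $\eta\to0$ we obtain (\ref{kato}).
\end{proof}

We apply this to an approximate Killing field on $M$. Let $L$ be a large universal constant, and set
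\[
U:=\{d_P\ge8,\ \ell_2\ge L\ell_1^{2/3}\},\qquad U':=\{d_U<1\}.
\]
On $U'$, both $\ell_1$ and $\ell_1/\ell_2$ are as small as we wish if $L$ is large. By Lemma \ref{loops}(1) and (\ref{words}), the loop $\gamma_1$ is unique there up to inversion, and it remains the shortest loop when the base point moves.

Let $c_j=-c_{-j}$, $|j|\le100$, be the numbers such that $p'(0)=\sum c_jp(j)$ for all polynomials $p$ of degree at most $200$. As in \cite{GV}, define in each chart
\[
X(y):=\sum_jc_j\exp_y^{-1}(\gamma_1^jy).
\]
Then $X$ is defined on $U'$ up to sign, and so $Z_q$ is a vector field on $U'$.

\begin{Lemma}\label{field}
The following estimates hold on $U'$.
\begin{enumerate}
\item $(X,F)=\xi(\gamma_1)+O(\ell_1^2)$ and $\|X\|_{C^4}\le C\ell_1$. The Lie derivative of $g$ along $X$ is $O(\ell_1^{100})$ in $C^3$.
\item $|X|\ge c\,\ell_1\ell_2^{10}\ge c\,\ell_1^{11}$.
\item $|f_+-f_-|\le C|X|$.
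\item If $d_U(x)\le r$, the mean value of $|Z_q|$ on $B(x,r)$ is at most $C\ell_1^{q-2}\log(1/\ell_2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Write $\Phi_Y^t$ for the flow of a field $Y$. In coordinates, start from $Y=\gamma_1-\mathrm{id}$ and iterate $Y\mapsto Y+\gamma_1-\Phi^1_Y$. By (\ref{product}), each step reduces the error by a factor $O(\ell_1)$ in every $C^k$ norm. We obtain $Y=O(\ell_1)$ with $\Phi_Y^j=\gamma_1^j+O(\ell_1^{100})$ for $|j|\le100$.

The maps $t\mapsto\exp_y^{-1}\Phi_Y^t(y)$ and $t\mapsto(\Phi_Y^t)^*g$ have hundredth derivative $O(\ell_1^{100})$. Apply the difference formula to them. The first gives $X=Y+O(\ell_1^{100})$. The second shows that the Lie derivative of $g$ along $Y$ is
\[
\sum_jc_j(\gamma_1^j)^*g+O(\ell_1^{100})=O(\ell_1^{100}).
\]
The other assertions follow from $X=\gamma_1-\mathrm{id}+O(\ell_1^2)$.

(2) Let $l$ be the length of the loop $\gamma_1$. By the proof of (1), $l\le C|X|+C\ell_1^{100}$. So it suffices to exclude $l\le c\,\ell_1\ell_2^{10}$ for a small $c$. Suppose this holds, and set $j_0=\lceil1/\ell_1\rceil$. All powers $\gamma_1^j$ with $|j|\le Cj_0\ell_2^{-10}$ then move the origin by less than $r$. By the pigeonhole argument of Lemma \ref{loops}(4), one of them, with $j$ a positive multiple of $j_0$, has norm less than $\ell_2$. By Lemma \ref{loops}(1), it equals $\gamma_1^k$ with $|k|<j_0$. This contradicts (\ref{torsion}).

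(3) By (1) and (2), we have $|\nabla f_\pm|\le C|X|$ and $|\nabla|X||\ge|f_+-f_-|-C|X|$. Follow the line of steepest descent of $|X|$ from a point $y$. If $|f_+-f_-|(y)\ge C_1|X(y)|$, then $|X|$ decreases along it at rate at least $(C_1-C)|X(y)|$, up to length $r$. For large $C_1$ this would produce a zero of $X$.

(4) By (3), $|Z_q|\le C\ell_1^q|X|^{-2}$. At a point of the chart where $|X|/\ell_1$ is small, $F/\ell_1$ has two singular values bounded below. So two components of $X/\ell_1$ are part of a uniformly controlled coordinate system near that point. It follows that $\{|X|\le t\ell_1\}\cap\tilde B(3r)$ has volume at most $Ct^2$. Together with (2), this gives
\[
\int_{\tilde B(3r)}|X|^{-2}\le C\ell_1^{-2}\log(1/\ell_2).
\]
We conclude by (\ref{average}).
\end{proof}

The proof of Lemma \ref{identity} used the Killing equation only through $\nabla X=F$, through $\nabla_vF=R(v\wedge X)$, and through one derivative of the latter. For the present field these hold up to $O(\ell_1^{100})$. The resulting errors in $\dv Z_q$, including the last term of (\ref{regularized}), are $O(\ell_1^{100}|X|^{-6})$. By Lemma \ref{field}(2), they are less than $1$ when $L$ is large. So on $U'$, in the sense of distributions,
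\begin{equation}\label{nu}
\nu:=\dv Z_1+1\ge0,\qquad\dv Z_{4/3}\ge c\,\ell_1^{-2/3}-1 .
\end{equation}
In particular, $\nu$ is a measure on $U'$.

\begin{Prop}\label{mass}
One has $\int_\Omega w\le C\chi$ and $\nu(U)\le C\chi$.
\end{Prop}

\begin{proof}
Let $\zeta=(1-d_U/r)_+$. Cover $\{0<d_U<r\}$, with bounded overlap, by balls of radius $r$ centred in this set. By Lemma \ref{loops}(3), these balls are contained in
\[
E:=\{x\in\Omega\mid d_P<9\ \text{ or }\ \ell_2\le C\ell_1^{2/3}\},
\]
and so is $\Omega\setminus U$. Where $\ell_2\le C\ell_1^{2/3}$, we have
\[
\ell_1^{-1}\log(1/\ell_2)\le Cw\,\ell_1^{-1/3}\ell_2^{2/3}\log(1/\ell_2)\le Cw\,\ell_2^{1/6}\log(1/\ell_2)\le Cw .
\]
Thus Lemma \ref{field}(4) and (\ref{nearP}) give
\begin{equation}\label{flux}
\int\zeta\dv Z_q\le C\int_E\ell_1^{q-2}\log(1/\ell_2)\le C\chi+C\int_\Omega\ell_1^{q-1}w .
\end{equation}
Take $q=4/3$. On $U$ we use (\ref{nu}), and on $\Omega\setminus U$ we use the second inequality in (\ref{flux}). Together with (\ref{int1}), this yields
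\[
\int_\Omega w\le C\chi+C\int_\Omega\ell_1^{-2/3}\le C\chi+C\int_\Omega\ell_1^{1/3}w .
\]
The part of the last term where $C\ell_1^{1/3}\le1/2$ is absorbed by the left-hand side, which is finite. On the remaining part $w$ is universally bounded, and $|M|\le C\chi$. This proves the first estimate. The second follows from (\ref{flux}) with $q=1$.
\end{proof}

\begin{Prop}\label{liouville1}
Consider a limit space for which $\ell_1(x_i)\to0$, $\inf_i\ell_2(x_i)>0$, and $\nu(B(x_i,R))\to0$ for every $R$. Then every closed and coclosed invariant one-form $\omega$ with $|\omega|\le Cw$ vanishes.
\end{Prop}

\begin{proof}
Notice that $B(x_i,R)\subset U$ for large $i$.

\emph{Step 1.} By Lemma \ref{field}, the fields $X/\ell_1(x_i)$ subconverge to a Killing field $X\in\n$. It has no zeros, and it is invariant up to sign. By (\ref{average}) and Lemma \ref{loops}(4), the lifts of $\ell_1(x_i)\nu$ to the charts tend to zero. Since $Z_1$ has degree $-1$, the limit field satisfies $\dv Z_1=0$.

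Lemma \ref{identity} now gives $\mathcal L^\pm f_\pm=0$. The functions $f_\pm$ do not vanish identically, so they are positive by the strong maximum principle. As $\mathcal L^\pm F^\pm=0$, we obtain
\[
0=\mathcal L^\pm f_\pm=f_\pm\,|\nabla(F^\pm/f_\pm)|^2 .
\]
Thus $F^+/f_+$ and $F^-/f_-$ are parallel complex structures of opposite orientations. Their product splits the metric locally into two surfaces, each of curvature $-3$. Continuing along the geodesics from the base point, we lift $X$ and all invariant tensors to $\HH^2\times\HH^2$.

Write $X=X'+X''$, with $\nabla X'=m'J'$ and $\nabla X''=m''J''$ on the two factors. Up to order, $2f_\pm=|m'\pm m''|$. These functions have no zeros, so we may assume that $|m'|>|m''|$ on the whole product. Then $m''$ is bounded. Since $\Delta m''=6m''$, Lemma \ref{maximum} gives $m''=0$, and so $X''=0$. Neither $X'$ nor $m'$ vanishes anywhere, so $X'$ is parabolic. We can therefore choose coordinates $(s,t,z)$, with $t>0$ and $z$ in the second factor, such that
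\[
g=\frac{ds^2+dt^2}{3t^2}+g'',\qquad X=\partial_s,\qquad|X|+|\nabla X|\asymp t^{-1}.
\]

\emph{Step 2.} We show that a harmonic function $v$ on the product with $|v|\le Cw$ vanishes. Divide the functions of Proposition \ref{super} by $w(x_i)\asymp\ell_1(x_i)^{-2/3}$ and pass to the limit. We obtain a $C^2$ function $u\ge0$ with
\[
u+|\nabla u|+t^{2/3}\le Cw,\qquad\Delta u\le-w+Ct^{2/3}.
\]
Now $\Delta t^{2/3}=-\frac23t^{2/3}$. So for large $C_1$ and small $c_1>0$, the function $\beta=u+C_1t^{2/3}+c_1w$ satisfies
\[
\beta\asymp w,\qquad|\nabla\beta|\le C\beta,\qquad\Delta\beta\le-c\beta .
\]
Lemma \ref{maximum}, with $Q=|v|/\beta$ and $W=2\nabla\log\beta$, gives $v=0$.

\emph{Step 3.} Write $\omega=d\phi$ with $\phi$ harmonic. By invariance, $a=\partial_s\phi$ is constant. The function $at$ is harmonic and $|at|\le|\omega|$, so $a=0$ by Step 2. Since $s\partial_s+t\partial_t$ is a Killing field, $t\partial_t\phi$ is now harmonic, and it vanishes for the same reason. So $\phi$ depends only on $z$.

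It remains to show that $w(0,t,z)\le C_zt^{2/3}$, for then we may let $t\to0$ to get $\omega=0$. In other words, we must show that the limit values of $\ell_2$ at $(0,t,z)$ are bounded below independently of $t$.

Let $\sigma$ be a small limit value of this kind. It is positive by Lemma \ref{loops}(3). The loops $\gamma_2$ subconverge to an isometry of norm $\sigma$ which preserves $X$. This isometry is a translation in $s$ times an isometry $\gamma''$ of the second factor. We have $\gamma''\ne1$, because $\gamma_1$ and $\gamma_2$ have angle at least $\pi/8$. After multiplication by powers of $\gamma_1$, we obtain loops which converge to $(\mathrm{id},\gamma'')$. Move them to $(0,1,z)$. There, in the limit, their norm is still at most $\sigma$ and their angle with $\gamma_1$ is $\pi/2$. So $\liminf\ell_2\le\sigma$ at $(0,1,z)$. This lower limit is positive and does not depend on $t$.
\end{proof}

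\section{Dimension of the first cohomology}

We first discard the classes which are visible near $P$.

\begin{Lemma}\label{codim}
There is a subspace $V\subset H^1(M;\R)$ of codimension at most $C\chi$ whose elements have representatives vanishing on $\{d_P\le10\}$.
\end{Lemma}

\begin{proof}
The image of $H_1(B(x,1))$ in $H_1(M;\R)$ has rank at most $C$. We recall Gromov's argument \cite{Gr2}. On the maximal free abelian cover, choose a lift $\bar x$ of $x$. The image is spanned by independent deck transformations $g_1,\dots,g_b$ which move $\bar x$ by at most $2$. Let $\Gamma_k=\langle g_1,\dots,g_k\rangle$. Some power of $g_k$ takes $\bar x$ to a distance in $(2,4]$ from $\Gamma_{k-1}\bar x$. Translating by $\Gamma_{k-1}$, we get a point of $\Gamma_k\bar x$ within distance $4$ of $\bar x$ and at distance more than $2$ from $\Gamma_{k-1}\bar x$. These $b$ points are $2$-separated, so $b\le C$.

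Now cover $\{d_P\le11\}$ by $C\chi$ balls $B(y_j,1/3)$, each of which meets at most $C$ others. After $C\chi$ linear conditions, a harmonic form has a primitive $\phi_j$ on every $B(y_j,1)$, which we normalize by $\phi_j(y_j)=0$. If two of the small balls meet, then $\phi_j-\phi_k$ is constant on their union. After $C\chi$ further conditions, all these constants vanish. The form is then exact on a neighbourhood of $\{d_P\le11\}$, and we subtract the differential of a cut-off primitive.
\end{proof}

Choose such representatives $\omega_0$ so that they depend linearly on the class. Let $h\in H^1_0(\Omega)$ solve $\Delta h=-\dv\omega_0$, and set $\omega=\omega_0+dh$. These forms are closed and coclosed on $\Omega$, and they are bounded by (\ref{boundary}). They make up a vector space $\mathcal H$. If $\omega=0$, then $\omega_0=-dh$ on $M$, where $h$ is extended by zero. Hence
\begin{equation}\label{reduction}
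b_1(M)\le\dim\mathcal H+C\chi .
\end{equation}

For $\delta>0$ define
\[
K_\delta:=\{d_P\le8\}\cup\{x\in\Omega\mid\ell_1(x)\ge\delta\}\cup\{x\mid\nu(U\cap B(x,r))\ge\delta\}.
\]
This set can be covered by $C_\delta\chi$ unit balls. For the first part, this follows from $\#P\le C\chi$. For the second, it follows from Lemma \ref{loops}(4) and $|M|\le C\chi$. For the third, it follows from Proposition \ref{mass}.

\begin{Prop}\label{localization}
There is a universal $\delta>0$ with the following property. If $0\ne\omega\in\mathcal H$ and $x\in\Omega$ satisfy
\begin{equation}\label{almostmax}
\frac{|\omega(x)|}{w(x)}\ge\frac12\sup_\Omega\frac{|\omega|}{w},
\end{equation}
then $d_{K_\delta}(x)\le1/\delta$.
\end{Prop}

\begin{proof}
Take counterexamples with $\delta_i\to0$. Then $d_P(x_i)\to\infty$, $\ell_1(x_i)\to0$, and $\nu(U\cap B(x_i,R))\to0$ for every $R$. By elliptic estimates, the forms $\omega_i/|\omega_i(x_i)|$ subconverge to a closed and coclosed invariant form $\omega$ on a limit space. It satisfies $|\omega|\le2w$, and $|\omega|=1$ at the base point. Along a further subsequence, either $\ell_2(x_i)\to0$ or $\inf_i\ell_2(x_i)>0$. The first case contradicts Proposition \ref{liouville2}, and the second contradicts Proposition \ref{liouville1}.
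\end{proof}

We can now prove our main result.

\begin{Theorem}\label{theorem}
There is a constant $C_0$ such that every closed, connected, non-flat Einstein four-manifold $M$ satisfies
\[
\sum_{k=0}^4b_k(M)\le C_0\,\chi(M).
\]
\end{Theorem}

\begin{proof}
We have $\chi\ge1$. Passing to a double cover does not decrease the real Betti numbers, so we may assume that $M$ is oriented. The sum is then $\chi+4b_1$. If the Einstein constant is non-negative, $b_1\le4$ by Bochner's theorem. So we may assume Hypothesis \ref{hyp}, and by (\ref{reduction}) it suffices to show that $\dim\mathcal H\le C\chi$.

Fix $\delta$ as in Proposition \ref{localization}. For small $t>0$, let $\mathcal N$ be a maximal $t^2$-separated subset of $\Omega\cap\{d_{K_\delta}\le1+1/\delta\}$. Then $\#\mathcal N\le C_t\chi$. We claim that, for a universal choice of $t$, a form $\omega\in\mathcal H$ which vanishes on $\mathcal N$ is zero. This gives $\dim\mathcal H\le4\,\#\mathcal N\le C\chi$.

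Suppose $\omega\ne0$. Choose $x$ satisfying (\ref{almostmax}), and normalize $|\omega(x)|=1$. Then $|\omega|\le C$ on $\Omega\cap B(x,1)$. By Proposition \ref{localization}, every point of this set lies within $t^2$ of $\mathcal N$. Let $y\in\Omega\cap B(x,1/2)$ have distance at least $t$ from $\partial\Omega$. The interior estimate gives $|\nabla\omega|\le C/t$ on $B(y,t/2)$, and therefore
\begin{equation}\label{small}
|\omega(y)|\le Ct .
\end{equation}

If $x$ has distance at least $t$ from $\partial\Omega$, we get $1\le Ct$. Otherwise $\omega=dh$ on $\Omega\cap B(x,1)$. Join each point of $\Omega\cap B(x,1/8)$ to $\partial\Omega$ by a shortest segment. We have $|\omega|\le C$ on the part within distance $t$ of the boundary, and (\ref{small}) on the rest. Thus $|h|\le Ct$ on $\Omega\cap B(x,1/8)$, and (\ref{boundary}) gives $1\le Ct$ again. For small $t$ this is a contradiction.
\end{proof}

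\begin{Rem}
The linear order is optimal, even for $b_1$ alone: the product of hyperbolic surfaces of genera $2$ and $p$ is Einstein, with $b_1=2p+4$ and $\chi=4p-4$. The proof uses compactness and gives no numerical value for $C_0$. It says nothing about torsion in homology.
\end{Rem}

\section{Connected sums: non-existence of Einstein metrics}

A closed flat four-manifold has $b_1\le4$. So Theorem \ref{theorem} shows that closed Einstein four-manifolds with a given Euler characteristic have only finitely many Poincar\'e polynomials. We draw two consequences.

\begin{Cor}
Let $N$ be a closed connected four-manifold. If $k>\max(4,C_0\chi(N))$, then no closed four-manifold with the Betti numbers of
\[
M_k:=N\,\#\,k(S^1\times S^3)\,\#\,k(S^2\times S^2)
\]
admits an Einstein metric.
\end{Cor}

\begin{proof}
We have $\chi(M_k)=\chi(N)$ and $b_1(M_k)\ge k$.
\end{proof}

For $N=S^4$, the manifold $M_k$ has Euler characteristic $2$ and signature $0$. Its simplicial volume and its minimal entropy vanish (see \cite{PP}), and it carries a metric of positive scalar curvature. So none of the obstructions recalled in the Introduction applies to it.

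Since the bound is linear, it can be applied to finite covers. It then also restricts manifolds with $b_1=0$.

\begin{Cor}
Let $M=N_1\#\cdots\#N_k$ be a closed non-flat Einstein four-manifold. If every $\pi_1(N_j)$ has a non-trivial finite quotient, then $k\le2C_0\chi(M)+2$.
\end{Cor}

\begin{proof}
Let $G_j$ be these quotients. Let $\hat M$ be the cover with group $G_1\times\dots\times G_k$, and let $D$ be its degree. View $M$ as a sphere with $k$ holes to which the summands are attached. The lifted decomposition of $\hat M$ is described by a connected graph with $kD$ edges and $D+\sum_jD/\#G_j$ vertices. Hence $b_1(\hat M)\ge D(k/2-1)$. On the other hand, Theorem \ref{theorem} gives $b_1(\hat M)\le C_0D\chi(M)$.
\end{proof}

For instance, a connected sum of more than $4C_0+2$ rational homology four-spheres with non-trivial finite fundamental groups admits no Einstein metric.

\end{document}
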